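\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Ab}{\overline{A}}

\begin{document}
\title{On the divisibility by two of the Ceresa cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\geq3$, embedded in its Jacobian $J$, and let $C^-$ be its image under $-1$. The cycle $C-C^-$ is homologous to zero, and Ceresa \cite{ceresa} proved that it is not algebraically equivalent to zero when $C$ is very general. Bloch and Esnault \cite{BE} found a method for proving that cycles of this kind are not divisible. By applying it to Ceresa cycles, Schoen \cite{schoen}, Rosenschon and Srinivas \cite{RS} and Totaro \cite{totaro} obtained varieties whose Chow groups are infinite modulo a prime. The method detects a cycle through its Abel--Jacobi class in Galois cohomology. The class of the generic Ceresa cycle is twice the class given by the Johnson homomorphism (see \cite{hain}), so the method does not decide whether $C-C^-$ itself is divisible by $2$.

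This is related to the problem of the existence of an integral Fourier transform. Let $(A,\theta)$ be a principally polarized abelian variety of dimension $g$ over an algebraically closed field, and let $\Theta\in\Pic(A)$ be a symmetric representative of $\theta$. We call an element of $\CH(A)_\Q$ {\it integral} if it comes from $\CH(A)$. Moonen and Polishchuk \cite{MP} asked to what extent the Fourier transform of a Jacobian can be defined with integer coefficients, and they constructed it, up to torsion, for hyperelliptic curves. Beckmann and de Gaay Fortman \cite{BdGF} showed that, modulo torsion, an integral Fourier transform exists if and only if $\Theta^{g-1}/(g-1)!$ is integral. By the theorem of Engel, de Gaay Fortman and Schreieder \cite{EGFS}, this fails for a very general $A$ of dimension at least $4$, because the cohomology class $\theta^{g-1}/(g-1)!$ is not algebraic. There is no such obstruction on a Jacobian, where this is the class of $C$, nor in dimension $3$. We settle both of these cases here.

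For two cycles $z,z'$, we write $z\equiv z'$ if a nonzero multiple of $z-z'$ is algebraically equivalent to zero.

\begin{theo}\label{main}
Let $C$ be a very general complex curve of genus $g\geq3$, with Jacobian $J$.

(i) The Ceresa cycle is nonzero in $\CH_1(J)/2$. In fact, there is no $y\in\CH_1(J)$ such that $C-C^-\equiv2y$.

(ii) The classes $\Theta^2/2$ and $\Theta^{g-1}/(g-1)!$ in $\CH(J)_\Q$ are not integral, and the Fourier transform of $J$ does not preserve integral classes.
\end{theo}

\begin{coro}\label{twist}
With $J$ as above, no $1$-cycle on $J$ which is invariant under $-1$ has for cohomology class an odd multiple of $\theta^{g-1}/(g-1)!$. Neither has any $1$-cycle on the quadratic twist of $J_{\C(t)}$ by $\C(\sqrt t)$.
\end{coro}

\begin{rema}{\rm The bound on $g$ is optimal, since $\Theta^2/2$ and $\Theta^{g-1}/(g-1)!$ are integral for $g\leq2$. For $g=3$ the theorem concerns the very general principally polarized abelian threefold. The integral Hodge conjecture holds for all complex abelian threefolds (see \cite{grabowski}, \cite{BdGF}), and the corollary shows that the minimal class can fail to be algebraic on an abelian threefold over $\C(t)$.}
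\end{rema}

Only two properties of the very general Jacobian enter the proof: it has large monodromy, and it has a suitable degeneration. Both can be tested on an individual abelian variety, and we will deduce Theorem \ref{main} from the following statement.

\begin{theo}\label{precise}
Let $(A,\theta)$ be a principally polarized abelian variety of dimension $g\geq3$ over a field $k$ of characteristic $0$. Assume that

(a) the homomorphism ${\rm Gal}(\kb/k)\rightarrow{\rm Sp}(A[2])\cong{\rm Sp}_{2g}(\F_2)$ is surjective;

(b) at some discrete valuation of a finite extension of $k$, $A$ has either purely toric reduction in characteristic $\neq2$, or good ordinary reduction in characteristic $2$.

Let $K\supset k$ be an algebraically closed field and let $m$ be an odd integer. Then

(i) there is no $z\in\CH^2(A_K)$ such that $2z\equiv m\Theta^2$;

(ii) if $z\in\CH_1(A_K)$ has cohomology class $m\theta^{g-1}/(g-1)!$, there is no $y\in\CH_1(A_K)$ such that $z-z^-\equiv2y$.
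\end{theo}

Taking $y=0$ in (ii), we obtain a criterion for the nonvanishing of Ceresa cycles which involves no period, height or Galois cohomology computation (see \cite{ELS}, \cite{SS} for other criteria).

\begin{coro}\label{criterion}
If the Jacobian of a curve of genus at least $3$ satisfies (a) and (b), then its Ceresa cycle has infinite order modulo algebraic equivalence.
\end{coro}

To prove Theorem \ref{precise}, we suppose that $\Theta^2=2z$. By lifting $z$ to the cohomology equivariant for $-1$ and restricting to the fixed points, we obtain a polynomial function $\mu$ of degree $4$ on $A[2]$. The Galois conjugates of $z$ differ from $z$ by torsion cycles, and (a) and (b) leave very few of these. This forces the sum of the values of $\mu$ on an isotropic $3$-dimensional subspace of $A[2]$ to be independent of the subspace, which is incompatible with the leading term of $\mu$.

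The bound on torsion cycles follows Bloch and Esnault \cite{BE} in the ordinary case, and is a variant of a degeneration argument of Gabber \cite[Appendice]{gabber} in the toric case. Diaz \cite{diaz} already combined the Bloch--Esnault theorem with the cohomology of the quotient by $-1$, in order to disprove the integral Hodge conjecture for Kummer varieties.

\begin{rema}{\rm In the last section we show that Theorem \ref{precise} applies to a positive proportion of plane quartics over $\Q$, and that assumption (a) cannot be removed.}
\end{rema}

\section{Torsion cycles and the quotient by $-1$}\label{sec1}

In this section $(A,\theta)$ is a principally polarized abelian variety of dimension $g\geq3$ over a field $k$ of characteristic $0$, and $\Ab=A_{\kb}$. Cohomology is \'etale cohomology. We put
$$H=H^1(\Ab,\Z/2)=\Pic(\Ab)[2]={\rm Hom}(A[2],\F_2),$$
and we view elements of $H^i(\Ab,\Z/2)=\bigwedge^iH$ as alternating $i$-forms on $A[2]$. The class of $\theta$ is then the Weil pairing.

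For a smooth variety $X$ over $\kb$, let $L(X)=H^4_{\text{\'et}}(X,\Z(2))$ be its \'etale motivic cohomology group. It is contravariant in $X$, and ${\rm Gal}(\kb/k)$ acts on it when $X$ is defined over $k$. We will use the following standard facts, which rest on the Merkurjev--Suslin theorem (see \cite{kahn1}, \cite{kahn2}).

\begin{enumerate}
\item There is a natural injection $\CH^2(X)\subset L(X)$.
\item For every $n$ there is a natural exact sequence
\begin{equation}\label{exact}
H^3(X,\mu_n^{\otimes2})\stackrel{\delta}{\longrightarrow}L(X)\stackrel{n}{\longrightarrow}L(X)\stackrel{\cl}{\longrightarrow}H^4(X,\mu_n^{\otimes2}),
\end{equation}
in which $\cl$ extends the cycle class map.
\item For a field $F$, one has $H^3_{\text{\'et}}(F,\Z(2))=0$. Hence $\delta$ is injective on the cohomology of $F$.
\end{enumerate}
We also denote by $\delta$ the Kummer map $H^1(X,\mu_n)\rightarrow\Pic(X)$. The product $\Z(1)\otimes\Z(1)\rightarrow\Z(2)$ gives
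\begin{equation}\label{product}
\delta(y\cup\cl(D))=\pm\,\delta(y)\cdot D\qquad\text{for } y\in H^1(X,\mu_n),\ D\in\Pic(X).
\end{equation}

\begin{lemm}\label{degeneration}
Assume (b). There is a Lagrangian subspace $\Pi_0\subset A[2]$ such that every $\tau\in H^3(\Ab,\Z/2)$ which vanishes at the generic point of $\Ab$ restricts to the zero $3$-form on $\Pi_0$.
\end{lemm}

\begin{proof}
Let $R\subset\kb$ be a strict henselization of the valuation ring given by (b), let $\kappa$ be its residue field, and let $G$ be the semiabelian scheme over $R$ which extends $A$. We are free to replace $R$ by its normalization in a finite extension, so we may assume that all points of $A[2]$ are rational over ${\rm Frac}\,R$. Let $F$ be the function field of $G$ and $\eta$ the generic point of the special fiber $G_0$.

Suppose first that $G_0=\mathbb{G}_m^g$ and that ${\rm char}\,\kappa\neq2$. We take $\Pi_0=G[2](R)\cong G_0[2]$. It has dimension $g$, and it is isotropic by the orthogonality theorem \cite[Expos\'e IX, 2.4]{SGA7}. A class $x\in H$ is represented by the double cover of the generic fiber deduced from multiplication by $2$ and the character $x$ of $A[2]$. As $2:G\rightarrow G$ is \'etale and surjective, this cover extends to an \'etale cover of $G$. Its restriction to $G_0$ is deduced in the same way from $x_{\mid\Pi_0}$. Thus $\tau$, being a polynomial in such classes, extends to $G$, and its restriction to $G_0$ is the image of $\tau_{\mid\Pi_0}$ under
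$$\textstyle\bigwedge^3\Pi_0^\vee\longrightarrow H^3(G_0,\Z/2).$$
Here $\Pi_0^\vee$ is identified with the space spanned by the Kummer classes $(u_1),\ldots,(u_g)$ of the coordinates. After enlarging $R$, the class $\tau$ vanishes in $H^3(F,\Z/2)$. The group $H^3(\kappa(\eta),\Z/2)$ injects into the cohomology of the henselization of $F$ at $\eta$, so $\tau$ vanishes at $\eta$. The classes $(u_i)\cup(u_j)\cup(u_l)$, $i<j<l$, are linearly independent at $\eta$, as one sees by taking iterated residues. Hence $\tau_{\mid\Pi_0}=0$.

Suppose now that $G_0$ is an ordinary abelian variety and that ${\rm char}\,\kappa=2$. Let $H_0\subset H$ be the group of $2$-torsion line bundles with trivial reduction. It is the group of points of a connected group scheme of multiplicative type and of order $2^g$, hence it is Lagrangian. We take for $\Pi_0$ its annihilator. Choose a basis $x_1,\ldots,x_{2g}$ of $H$ whose last $g$ elements span $H_0$, and write
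$$\tau=\sum_{i<j<l}c_{ijl}\,x_i\cup x_j\cup x_l.$$
Each $x_i$ is given by a line bundle on $G$ with a trivialization of its square. The square of a generator at $\eta$ is a unit $f_i\in\mathcal{O}_{G,\eta}^*$ whose Kummer class is $x_i$ at the generic point of $\Ab$. After enlarging $R$, the element $\sum c_{ijl}\{f_i,f_j,f_l\}$ of $K_3^M(F)/2$ has zero image in $H^3(F,\Z/2)$. It is therefore zero, by the injectivity of the norm residue homomorphism \cite{MS}. Specializing to $K_3^M(\kappa(\eta))/2$ and applying $d\log$, we get
$$\sum c_{ijl}\,\omega_i\wedge\omega_j\wedge\omega_l=0,\qquad\omega_i=d\log (f_{i\mid G_0}).$$
The form $\omega_i$ is the regular $1$-form attached to the reduction of the line bundle $x_i$. As $G_0$ is ordinary, this construction gives an isomorphism
$$\Pic(G_{0,\overline\kappa})[2]\otimes\overline\kappa\cong H^0(G_{0,\overline\kappa},\Omega^1).$$
So $\omega_1,\ldots,\omega_g$ is a basis of the invariant $1$-forms, and $\omega_i=0$ for $i>g$. It follows that $c_{ijl}=0$ whenever $l\leq g$, which means that $\tau_{\mid\Pi_0}=0$.
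\end{proof}

\begin{prop}\label{torsion}
Assume (a) and (b).

(i) If $\tau\in H^3(\Ab,\Z/2)$ and $\delta(\tau)\in\CH^2(\Ab)$, then $\tau$ vanishes on every isotropic subspace of $A[2]$, and $\tau\in\theta\wedge H$.

(ii) The $2$-primary torsion subgroup of $\CH^2(\Ab)$ is divisible.
\end{prop}

\begin{proof}
(i) The class $\delta(\tau)$ is algebraic, so it vanishes at the generic point. By fact 3 above, so does $\tau$, and Lemma \ref{degeneration} gives $\tau_{\mid\Pi_0}=0$. The same applies to all Galois conjugates of $\tau$. By (a) and Witt's theorem, $\tau$ vanishes on every Lagrangian subspace, hence on every isotropic one.

Let $e_1,f_1,\ldots,e_g,f_g$ be a symplectic basis of $A[2]$. Then $\tau$ vanishes on any three basis vectors with distinct indices. If $i,j,l$ are distinct and $u\in\{e_l,f_l\}$, the vectors $u$, $e_i+e_j$, $f_i+f_j$ span an isotropic subspace, and therefore
$$\tau(u,e_i,f_i)=\tau(u,e_j,f_j).$$
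Let $x\in H$ be the linear form taking this common value on each basis vector $u$. The forms $\tau$ and $\theta\wedge x$ agree on all triples of basis vectors, so they are equal.

(ii) Let $M=H^3(\Ab,\Q_2/\Z_2(2))$. The $2$-adic cohomology of $\Ab$ has no torsion, so $M[2]=H^3(\Ab,\Z/2)$. Let $N\subset M$ be the inverse image of $\CH^2(\Ab)$ under $\delta$. By (\ref{exact}), the $2$-primary torsion subgroup of $\CH^2(\Ab)$ is $\delta(N)$. By (\ref{product}), $N$ contains the divisible group
$$D=\theta\cup H^1(\Ab,\Q_2/\Z_2(1)),$$
so we can write $N=D\oplus D'$. By (i) we have $N[2]\subset D$. Hence $D'[2]=0$, and $N=D$.
\end{proof}

We next introduce a smooth approximation to the quotient of $\Ab$ by $-1$. Let $U=\mathbb{A}^3_{\kb}\setminus\{0\}$ and
$$B=U/\pm1,\qquad X=(\Ab\times U)/\pm1,$$
the action being diagonal. Both varieties are defined over $k$. A $k$-point of $U$ gives an embedding $j:\Ab\rightarrow X$ as a fiber of $X\rightarrow B$, and each $p\in A[2]$ gives a section $i_p:B\rightarrow X$.

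Over $\C$, the variety $B$ has the homotopy type of $\mathbb{R}\mathbb{P}^5$. So $H^*(B,\Z/2)=\F_2[w]/(w^6)$, where $w$ is the class of the double cover $U\rightarrow B$. The element $c=\delta(w)$ of $\Pic(B)$ satisfies $2c=0$ and $\cl(c)=w^2$. We keep the notation $w$, $c$ for the pull-backs to $X$. To a class $\xi\in H^d(X,\Z/2)$ with $d\leq4$, we attach the function $\widehat\xi:A[2]\rightarrow\F_2$ defined by
$$i_p^*\xi=\widehat\xi(p)\,w^d.$$
This construction is compatible with products and with the Galois action.

Let $P_d$ be the space of polynomial functions of degree at most $d$ on $A[2]$. The squarefree monomials of degree at most $d$ in a basis of $H$ form a basis of $P_d$, and $P_d/P_{d-1}=\bigwedge^dH$. We call the image of a function in this quotient its term of degree $d$.

\begin{lemm}\label{functions}
(i) For $d\leq4$, the map $\xi\mapsto\widehat\xi$ is an isomorphism from $H^d(X,\Z/2)$ to $P_d$, and $j^*\xi$ is the term of degree $d$ of $\widehat\xi$. In particular $j^*$ is surjective.

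(ii) If $\xi$ has degree $1$ or $3$, then $\cl(\delta(\xi))$ and $\xi$ have the same associated function.
\end{lemm}

\begin{proof}
(i) A nonzero $x\in H$ defines an isogeny $A'\rightarrow\Ab$ of degree $2$. The double cover $(A'\times U)/\pm1$ of $X$ has a class $\widetilde x\in H^1(X,\Z/2)$ with $j^*\widetilde x=x$. If $p'\in A'$ lies over $p\in A[2]$, then $2p'$ is the element $x(p)$ of the kernel $\Z/2$ of the isogeny. Hence $-1$ exchanges the two points over $p$ exactly when $x(p)=1$. This says that the function attached to $\widetilde x$ is $x$.

Let $x_1,\ldots,x_{2g}$ be a basis of $H$. By the Leray--Hirsch theorem for $X\rightarrow B$, the classes
$$w^{d-r}\,\widetilde x_{i_1}\cdots\widetilde x_{i_r},\qquad r\leq d,\quad i_1<\cdots<i_r,$$
form a basis of $H^d(X,\Z/2)$. Their functions are the squarefree monomials $x_{i_1}\cdots x_{i_r}$. As $j^*w=0$, this proves (i).

(ii) By naturality it is enough to check this on $B$. There we have $\delta(w)=c$, and $\delta(w^3)=c^2$ by (\ref{product}). These have classes $w^2$ and $w^4$.
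\end{proof}

A symmetric line bundle $\Theta$ representing $\theta$ admits a linearization for the action of $-1$. It thus defines an element $t\in\Pic(X)$ with $j^*t=\Theta$.

\begin{lemm}\label{half}
The class $\gamma=t(t+c)\in L(X)$ is Galois invariant and divisible by $2$ in $L(X)$, and $j^*\gamma=\Theta^2$.
\end{lemm}

\begin{proof}
The last assertion holds because $j^*c=0$. If $q$ is the function attached to $\cl(t)$, the function attached to $\cl(\gamma)$ is $q(q+1)=0$. So $\cl(\gamma)=0$ in $H^4(X,\Z/2)$ by Lemma \ref{functions}, and $\gamma$ is divisible by $2$ by (\ref{exact}).

A Galois conjugate of $t$ has the form $t+s$, where $s$ comes from a linearized line bundle on $\Ab$ whose square is trivial. The involution acts trivially on the fiber of this square at the origin, so the square is trivial as a linearized bundle. Thus $2s=0$, and $s=\delta(y)$ for some $y\in H^1(X,\Z/2)$. By (\ref{product}),
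$$(t+s)(t+s+c)-t(t+c)=s(s+c)=\delta\bigl(y\cup\cl(s+c)\bigr).$$
By Lemma \ref{functions}, the class $y\cup\cl(s+c)$ has associated function $\widehat y\,(\widehat y+1)=0$, and is therefore zero.
\end{proof}

For a function $\mu$ on $A[2]$ and a subspace $\Pi\subset A[2]$ of dimension $3$, we put
$$\mu[\Pi]=\sum_{p\in\Pi}\mu(p)\in\F_2.$$
Let $v_1,v_2,v_3$ be a basis of $\Pi$. In the corresponding coordinates $s_1,s_2,s_3$, this sum is the coefficient of $s_1s_2s_3$ in the squarefree expression of $\mu_{\mid\Pi}$. It vanishes on $P_2$, and for a product $\ell_1\ell_2\ell_3$ of linear forms it is $\det(\ell_a(v_b))$. So if $\nu\in P_3$ has term of degree $3$ equal to $\tau$, then
\begin{equation}\label{cubic}
\nu[\Pi]=\tau(v_1,v_2,v_3).
\end{equation}

\begin{lemm}\label{quartic}
Let $x_1,y_1,\ldots,x_g,y_g$ be symplectic coordinates on $A[2]$, let $\mu_0=\sum_{i<j}x_iy_ix_jy_j$, and let $\mu\in\mu_0+P_3$. Then $\mu[\Pi]$ is not constant as $\Pi$ ranges over the isotropic subspaces of dimension $3$.
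\end{lemm}

\begin{proof}
By restricting to the subspace where $x_i=y_i=0$ for $i>3$, we may assume that $g=3$. For a symmetric $3\times3$ matrix $S$ over $\F_2$, the subspace $\Pi_S=\{y=Sx\}$ is isotropic. On $\Pi_S$, the monomial $x_1y_1x_2y_2$ can be nonzero only at the two points where $x_1=x_2=1$, and the sum of its values there is
$$S_{11}S_{23}+S_{22}S_{13}+S_{12}S_{13}+S_{12}S_{23}+S_{13}S_{23}.$$
Adding the two analogous expressions, we find
\begin{equation}\label{muzero}
\mu_0[\Pi_S]=S_{12}S_{13}+S_{12}S_{23}+S_{13}S_{23}.
\end{equation}
By (\ref{cubic}), the difference $\mu[\Pi_S]-\mu_0[\Pi_S]$ is a fixed linear combination of $1$ and of the minors of $S$.

Consider the following three families of matrices, in which the letters range over $\F_2$:
$$\begin{pmatrix}0&0&a\\0&0&b\\a&b&0\end{pmatrix},\qquad
\begin{pmatrix}0&a&0\\a&0&0\\0&0&b\end{pmatrix},\qquad
\begin{pmatrix}a&0&0\\0&b&0\\0&0&e\end{pmatrix}.$$
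For a function $\varphi$ of $S$, let $\Sigma(\varphi)$ be the sum of its values on these $4+4+8$ matrices, counted with repetitions. Clearly $\Sigma(1)=0$. The minors whose sum over one of the families is nonzero are $S_{12}S_{33}-S_{13}S_{23}$, for the first and the second family, and $\det S$, for the second and the third. So $\Sigma$ vanishes on every minor. The function (\ref{muzero}) has sum $1$ over the first family and vanishes on the other two. Hence $\Sigma(\mu[\Pi_S])=1$, and $\mu[\Pi_S]$ is not constant.
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{precise}]
(i) Suppose that $2z\equiv m\Theta^2$. Subtracting $\frac{m-1}{2}\Theta^2$ from $z$, we may assume that $m=1$. The group of algebraically trivial cycle classes on $A_K$ is divisible, so after changing $z$ by such a class, $n(2z-\Theta^2)=0$ for some $n>0$. By spreading out this relation and specializing, we may assume that $K=\kb$. By Proposition \ref{torsion}(ii), every torsion element of $\CH^2(\Ab)$ is divisible by $2$. Changing $z$ once more, we have
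$$2z=\Theta^2\quad\text{in }\CH^2(\Ab).$$

We first lift $z$ to $X$. By Lemma \ref{half}, there is $\zeta_0\in L(X)$ with $2\zeta_0=\gamma$. The class $z-j^*\zeta_0$ is killed by $2$. By (\ref{exact}) and Lemma \ref{functions}(i), it equals $\delta(j^*\xi)$ for some $\xi\in H^3(X,\Z/2)$. The class $\zeta=\zeta_0+\delta(\xi)$ then satisfies
$$2\zeta=\gamma,\qquad j^*\zeta=z.$$
Let $\mu\in P_4$ be the function attached to $\cl(\zeta)$. Its term of degree $4$ is $\cl(z)$. The $2$-adic cohomology of $\Ab$ has no torsion, so the $2$-adic class of $z$ is $\theta^2/2$. In a symplectic basis we have $\theta=\sum x_i\wedge y_i$, and hence $\theta^2/2=\sum_{i<j}x_i\wedge y_i\wedge x_j\wedge y_j$. Thus $\mu\in\mu_0+P_3$, in the notation of Lemma \ref{quartic}.

Now let $\sigma\in{\rm Gal}(\kb/k)$. As $\gamma$ is invariant, $\sigma\zeta-\zeta$ is killed by $2$, so
$$\sigma\zeta-\zeta=\delta(\xi_\sigma)\quad\text{for some }\xi_\sigma\in H^3(X,\Z/2).$$
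Applying $\cl$ and Lemma \ref{functions}(ii), we get
$$\mu\circ\sigma^{-1}-\mu=\widehat{\xi_\sigma}.$$
The right hand side lies in $P_3$, and its term of degree $3$ is $j^*\xi_\sigma$. Applying $j^*$ instead, we get
$$\delta(j^*\xi_\sigma)=\sigma z-z\in\CH^2(\Ab).$$
By Proposition \ref{torsion}(i), the form $j^*\xi_\sigma$ vanishes on all isotropic subspaces. Formula (\ref{cubic}) now gives
$$\mu[\sigma^{-1}\Pi]=\mu[\Pi]$$
for every isotropic subspace $\Pi$ of dimension $3$. By (a) and Witt's theorem, the Galois group permutes these subspaces transitively. So $\mu[\Pi]$ does not depend on $\Pi$, and this contradicts Lemma \ref{quartic}.

(ii) We use Beauville's decomposition $\CH^p(A_K)_\Q=\bigoplus_s\CH^p_{(s)}$, where $[n]^*$ acts on $\CH^p_{(s)}$ by $n^{2p-s}$. It has the following properties \cite{beauville1}, \cite{beauville2}. One has $\CH^p_{(s)}=0$ unless $p-g\leq s\leq p$. The index $s$ is additive under the Pontryagin product $*$. The Fourier transform maps $\CH^p_{(s)}$ isomorphically onto $\CH^{g-p+s}_{(s)}$. Finally, the class $\Gamma=\Theta^{g-1}/(g-1)!$ satisfies
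$$\frac{\Gamma^{*r}}{r!}=\frac{\Theta^{g-r}}{(g-r)!}.$$
By Fourier transform, it follows that $\CH^{g-1}_{(s)}=0$ for $s<0$, that $\CH^{g-1}_{(0)}$ injects into cohomology, and that $\CH^2_{(2)}$, which comes from zero-cycles of degree $0$, consists of algebraically trivial classes.

Write $z=\sum_{s\geq0}z_s$ accordingly, so that $z_0=m\Gamma$ and $z^-=\sum(-1)^sz_s$. Suppose that $z-z^-\equiv2y$. The integral cycle $z'=z-y$ then satisfies
$$z'\equiv m\Gamma+z_2+z_4+\cdots.$$
If $E\subset A_K$ is an irreducible curve, $E^{*r}/r!$ is integral, being the push-forward of the $r$-th symmetric product of the normalization of $E$. By the multinomial formula, $(z')^{*(g-2)}/(g-2)!$ is therefore the class of some $Z\in\CH^2(A_K)$. Modulo algebraic equivalence, it has components only in even indices $s\geq0$. The component of index $2$ is algebraically trivial, and those of higher index vanish. Hence
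$$2Z\equiv m^{g-2}\,\Theta^2,$$
which contradicts (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal{H}$ be the Hilbert scheme of tricanonically embedded stable curves of genus $g$ over $\Q$. It is smooth and geometrically irreducible \cite{DM}. Let $k$ be its function field and $A$ the Jacobian of the generic curve. The mapping class group surjects onto ${\rm Sp}_{2g}(\F_2)$, and $\mathcal{H}$ is a torsor under a connected group over the moduli stack, so (a) holds. Blow up a closed point of $\mathcal{H}$ corresponding to a curve all of whose geometric components are rational. At the valuation of $k$ given by the exceptional divisor, $A$ has purely toric reduction, so (b) holds.

A very general complex curve is obtained from the generic curve through an embedding $k\subset\C$. We can thus apply Theorem \ref{precise} to $J=A_\C$. Part (ii) of that theorem, with $z=C$, gives (i). Part (i) shows that $\Theta^2/2$ is not integral. If $\Theta^{g-1}/(g-1)!$ were the class of an integral cycle $z$, we would have $z-z^-\equiv0$, again contradicting part (ii). This class is, up to sign, the Fourier transform of the integral class $\Theta$ \cite{beauville1}, which gives the last assertion.
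\end{proof}

\begin{proof}[Proof of Corollary \ref{twist}]
The first statement is Theorem \ref{precise}(ii) with $y=0$. For the second, put $u=\sqrt t$ and let $\sigma$ be the automorphism $u\mapsto-u$ of $\C(u)$. A $1$-cycle on the twist gives a class $z\in\CH_1(J_{\C(u)})$ with $\sigma z=z^-$. As $\sigma$ preserves the local ring at $u=0$ and acts trivially on its residue field, $z$ and $\sigma z$ have the same specialization to $\CH_1(J)$. This specialization is thus invariant under $-1$. It has the same cohomology class as $z$, so Theorem \ref{precise}(ii) applies to it with $y=0$.
\end{proof}

\section{Two examples}

We first show that Theorem \ref{precise} applies to many curves over $\Q$. Let
$$F_0=(x^2+y^2+z^2+xy+yz+zx)^2+xyz(x+y+z).$$
For a ternary quartic form $G$ with integer coefficients, let $C_G$ be the plane curve $F_0+2G=0$.

\begin{prop}
For all $G\in\Z^{15}$ outside a set of density zero, the Jacobian of $C_G$ satisfies (a) and (b) over $\Q$. In particular, the Ceresa cycle of the complex curve $C_G$ has infinite order modulo algebraic equivalence and is not divisible by $2$.
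\end{prop}

\begin{proof}
Modulo $2$, the partial derivatives of $F_0$ are $yz(y+z)$, $xz(x+z)$ and $xy(x+y)$. Their common zeros are the seven points of $\mathbb{P}^2(\F_2)$, and $F_0$ takes the value $1$ at each of them. So $C_G$ has smooth reduction at $2$. The entries of the Hasse--Witt matrix of the reduction are the coefficients in $F_0$ of the monomials with exponent $2u-v$, where $u,v\in\{(2,1,1),(1,2,1),(1,1,2)\}$. Modulo $2$, this is the identity matrix. The reduction is thus ordinary, and (b) holds for every $G$.

The family of smooth plane quartics has geometric monodromy group ${\rm Sp}_6(\F_2)$ on the $2$-torsion of the Jacobian \cite{harris}. So (a) holds for $G$ outside a thin set, and thin sets have density zero \cite[Chapters 9 and 13]{serre}.
\end{proof}

Our second example shows the role of assumption (a). Let $C$ be the generic hyperelliptic curve of genus $3$. It degenerates to a rational curve with three nodes, so its Jacobian $A$ satisfies (b). If $C$ is embedded in $\Ab$ by means of a Weierstrass point, then $C=C^-$, and the conclusion of Theorem \ref{precise} fails.

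One can see where the argument stops. The subvariety $(C\times U)/\pm1$ of $X$ has a class in $H^4(X,\Z/2)$. The associated function $\mu$ is the characteristic function of the set of eight Weierstrass points in $A[2]$. The Galois group acts on $A[2]$ through $\mathfrak{S}_8\subset{\rm Sp}_6(\F_2)$, which has two orbits on the $135$ Lagrangian subspaces. We have $\mu[\Pi]=0$ on the $105$ subspaces given by a partition of the Weierstrass points into four pairs, and $\mu[\Pi]=1$ on the other $30$. Thus $\mu[\Pi]$ is Galois invariant without being constant.

\begin{thebibliography}{99}
\bibitem{beauville1} A. Beauville, Quelques remarques sur la transformation de Fourier dans l'anneau de Chow d'une vari\'et\'e ab\'elienne, in {\it Algebraic geometry (Tokyo/Kyoto, 1982)}, Lecture Notes in Math. 1016, Springer (1983), 238--260.
\bibitem{beauville2} A. Beauville, Sur l'anneau de Chow d'une vari\'et\'e ab\'elienne, Math. Ann. 273 (1986), 647--651.
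\bibitem{BdGF} T. Beckmann, O. de Gaay Fortman, Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties, Compos. Math. 159 (2023), 1188--1213.
\bibitem{BE} S. Bloch, H. Esnault, The coniveau filtration and non-divisibility for algebraic cycles, Math. Ann. 304 (1996), 303--314.
\bibitem{ceresa} G. Ceresa, $C$ is not algebraically equivalent to $C^-$ in its Jacobian, Ann. of Math. 117 (1983), 285--291.
\bibitem{gabber} J.-L. Colliot-Th\'el\`ene, Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees, with an appendix by O. Gabber, Enseign. Math. 48 (2002), 127--146.
\bibitem{DM} P. Deligne, D. Mumford, The irreducibility of the space of curves of given genus, Publ. Math. IH\'ES 36 (1969), 75--109.
\bibitem{diaz} H. A. Diaz, On the unramified cohomology of certain quotient varieties, Math. Z. 296 (2020), 261--273.
\bibitem{ELS} J. Ellenberg, A. Logan, P. Srinivasan, Certifying nontriviality of Ceresa classes of curves, preprint (2024).
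\bibitem{EGFS} P. Engel, O. de Gaay Fortman, S. Schreieder, Matroids and the integral Hodge conjecture for abelian varieties, arXiv:2507.15704.
\bibitem{grabowski} C. Grabowski, {\it On the integral Hodge conjecture for $3$-folds}, Ph.D. thesis, Duke University (2004).
\bibitem{SGA7} A. Grothendieck, {\it Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I)}, Lecture Notes in Math. 288, Springer (1972).
\bibitem{hain} R. Hain, Torelli groups and geometry of moduli spaces of curves, in {\it Current topics in complex algebraic geometry}, MSRI Publ. 28 (1995), 97--143.
\bibitem{harris} J. Harris, Galois groups of enumerative problems, Duke Math. J. 46 (1979), 685--724.
\bibitem{kahn1} B. Kahn, Applications of weight-two motivic cohomology, Doc. Math. 1 (1996), 395--416.
\bibitem{kahn2} B. Kahn, Classes de cycles motiviques \'etales, Algebra Number Theory 6 (2012), 1369--1407.
\bibitem{MS} A. Merkurjev, A. Suslin, The norm residue homomorphism of degree three, Math. USSR-Izv. 36 (1991), 349--367.
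\bibitem{MP} B. Moonen, A. Polishchuk, Divided powers in Chow rings and integral Fourier transforms, Adv. Math. 224 (2010), 2216--2236.
\bibitem{RS} A. Rosenschon, V. Srinivas, The Griffiths group of the generic abelian $3$-fold, in {\it Cycles, motives and Shimura varieties}, Tata Inst. Fund. Res. (2010), 449--467.
\bibitem{schoen} C. Schoen, Complex varieties for which the Chow group mod $n$ is not finite, J. Algebraic Geom. 11 (2002), 41--100.
\bibitem{serre} J.-P. Serre, {\it Lectures on the Mordell--Weil theorem}, Vieweg (1989).
\bibitem{SS} A. Shnidman, N. Sweeting, Nonvanishing of modified diagonal classes via semistable reduction, arXiv:2612.00336.
\bibitem{totaro} B. Totaro, Complex varieties with infinite Chow groups modulo $2$, Ann. of Math. 183 (2016), 363--375.
\end{thebibliography}

\end{document}
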